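# An L² index theorem for Hamiltonian loop group spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We quantize a proper Hamiltonian loop group space by a Dirac operator on a measure completion of the infinite-dimensional manifold itself. The operator acts on all square-integrable spinors, and its symbol is Clifford multiplication for an invariant Sobolev metric. At large level it is essentially self-adjoint, has a spectral gap, and has no odd harmonic spinors. Its kernel is a finite sum of irreducible positive energy representations, equal to Song's quantization of the associated quasi-Hamiltonian space.

## 1. Introduction

Consider a compact Hamiltonian $G$-manifold with a prequantum line bundle $L$. A compatible almost complex structure gives a graded spinor bundle $S$ and Dirac operators $D_k$ on $L^2(S\otimes L^k)$, whose indices quantize the manifold. For large $k$ more is true [BU, MM]. The nonzero spectrum of $D_k^2$ is at least $ck$, there are no odd harmonic spinors, and the quantization is the representation $\ker D_k$.

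Now let $\mathcal M$ be a Hamiltonian $LG$-space with proper moment map. Its quantization should be a positive energy representation obtained in the same way. But $\mathcal M$ is infinite-dimensional, and the existing definitions avoid analysis on it. They use symplectic quotients [MW1], a $K$-homology push-forward from the quasi-Hamiltonian space $M=\mathcal M/\Omega G$ [AMM, Me], or a finite-dimensional transversal [LMS, LS]. Song [S] constructs a Dirac operator after replacing the missing space $L^2(LG)$ by the Wess–Zumino–Witten space $\bigoplus V_\Lambda\otimes V_\Lambda^*$, so positivity of the energy is built in. Takata [Ta] uses a similar substitute for loop groups of tori.

In this paper we do the analysis on $\mathcal M$. We complete $\mathcal M$ to a measure space, and consider the Dirac operator $\mathcal D$ of an invariant metric of Sobolev order $s\in(0,\frac12)$, acting on all square-integrable spinors. Our main result, Theorem 6.3, says that for large level $k$ the finite-dimensional picture survives:

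$$\operatorname{spec}\mathcal D^2\subset\{0\}\cup[ck,\infty),\qquad \ker\mathcal D^-=0,\qquad \ker \mathcal D^+\cong Q(M),$$

where $Q(M)$ is Song's index. No energy condition is imposed on the Hilbert space. That harmonic spinors have positive energy, with finite multiplicities, is part of the conclusion. We do not treat small levels, nor the endpoint $s=\frac12$ of metrics compatible with the symplectic form.

The key is the range of $s$. Song's cubic operator corresponds to $s=0$. For $s>0$ and large $k$, smooth functions of finitely many coordinates have square-integrable gradient, so $\mathcal D$ is densely defined. For $s<\frac12$, the curvature of the line bundle dominates the infinitely many torsion terms in the Weitzenböck formula. The homogeneous Sobolev metrics were studied by Freed [F], and Teleman [Te] used a Nakano identity for algebraic vanishing theorems. Our patching of cross-sections follows [S].

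Section 3 is preparatory, and no priority is claimed for it. Invariant measures on formal completions are due to Pickrell [P1]; see also [P2] and Baverez [B]. Propositions 3.1 and 3.3 are versions of statements (0.1.3) and (0.1.6) of [P1]. We prove the precise forms that we need.

## 2. Loop groups and their formal completion

### 2.1 Loop groups

Let $G$ be compact, simple and simply connected, with the basic inner product and dual Coxeter number $h$. Let
$$\hat{\mathfrak g}=\mathfrak g_{\mathbb C}[z,z^{-1}]\oplus\mathbb Cc=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$$
be the affine algebra, with simple roots $\alpha_i$, fundamental weights $\Lambda_i$, null root $\delta$ and Weyl vector $\rho$. Let $\mathbf G$ be its Kac–Moody group, with Cartan subgroup $\mathbf{TA}$ ($\mathbf T$ compact). The unitary form $\mathbf K$ is the central extension of the polynomial loop group of $G$, and is generated by the subgroups $SU(2)_i$.

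We write $\mathcal P_k$ for the dominant weights of level $k$, and $V_\Lambda$ for the irreducible positive energy representation with unit highest vector $v_\Lambda$ [PS]. Throughout $k\ge 2h$.

A *root subgroup* is a group $SU(2)_\tau$, where $\tau=\alpha+n\delta$ is a positive real root, or, for $n\geq1$, a conjugate of it by a constant loop. The raising operators of root subgroups span $\mathfrak n^+$. A weight vector in a unitary representation is *highest* if it is finite under every root subgroup and killed by all these raising operators.

### 2.2 Measures on the formal completion

The formal completion $\mathcal G\supset\mathbf G$ is described in [P1, I.1–2]. It carries left and right actions of $\mathbf G$, loop rotations, an anti-involution $*$, and a Birkhoff decomposition. The big cell consists of the products $x=n_-\eta\, n_+$, with $\eta\in\mathbf{TA}$ and $n_\pm$ in the pro-unipotent groups $\mathbf N^\pm$.

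Matrix coefficients $\langle xv,v'\rangle$ of finite energy vectors are functions on $\mathcal G$. Put $\Delta_\Lambda(x)=\langle xv_\Lambda,v_\Lambda\rangle=\eta^\Lambda$. The ratios $y=\langle xv,v_{\Lambda_i}\rangle/\Delta_{\Lambda_i}(x)$ are coordinates on $\mathbf N^+$. We also allow the *slices* $q^\partial\mathcal G$ of $\mathcal G\rtimes\mathbb C^*$, where $q>0$ and $q^\partial$ dilates $z$. A slice is isomorphic to $\mathcal G$ as a left space, and also as a right space.

A function $F$ has *degree $k$* if it is homogeneous of degree $k$ under the central $\mathbb C^*$. A *measure $\mu$ of level $k$* assigns to each such Borel function a measure $|F|^2\mu$ on the big cell modulo $\mathbb C^*$, compatibly with multiplication by functions of degree $0$. It defines a Hilbert space $L^2(\mu)$. We call $\mu$ *normal* if it is invariant under the right action of $\mathbf K$, the left action of $\mathbf T$, and rotations.

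A function has *weights* $(\Lambda',\Lambda)$ if it transforms under rotations and the two actions of $\mathbf T$ like $\langle xv,v'\rangle$, with $v'$ of weight $\Lambda'$ and $v$ of weight $\Lambda$. The pair is defined up to adding a common multiple of $\delta$.

## 3. The invariant measure

### 3.1 Existence

**Proposition 3.1.** *There is a normal, left invariant measure $\mu_0$ of level $k$ with $\Delta_\Lambda\in L^2(\mu_0)$ for all $\Lambda\in\mathcal P_k$.*

*Proof.* Put $w=\sum_{\Lambda\in\mathcal P_k}|\Delta_\Lambda|^2$. As in [P1], we take a limit of tilted Gaussian measures.

*Step 1: approximations.* Fix $\beta\ge1$, let $N\to\infty$, and put $N_1=\beta N$. Let $A:S^1\to\mathfrak g$ be Gaussian with action $\frac1{2N}\int(|A|^2+|A'|^2/N_1^2)$, and let $u\in G$ be Haar distributed. Solve $g_0'=Ag_0$, $g_0(0)=1$, and put $g(\theta)=g_0(\theta)u\exp(\theta Y/2\pi)$, where $Y$ is a bounded Borel logarithm of $u^{-1}g_0(2\pi)^{-1}u$. This is a loop of class $H^1$.

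A polynomial loop $\kappa$, with $B=\kappa^{-1}\kappa'$, acts by $A\mapsto\mathrm{Ad}_\kappa(A+B)$, $u\mapsto\kappa(0)u$. It sends $g$ to $\kappa g$. By Girsanov's formula its Jacobian $R_\kappa$ satisfies
$$-\log R_\kappa=\frac1N\int\langle A,B\rangle+\frac1{NN_1^2}\int\langle B'+[B,A],dA\rangle+\frac1{2N}\int\Big(|B|^2+\frac{|B'+[B,A]|^2}{N_1^2}\Big).\tag{3.1}$$

Take two independent copies, put $x=g_1g_2^{-1}$, and let $P_N$ be their law tilted by $w(x)/Z$. Each lower Birkhoff stratum meets the left $SU(2)_i$-orbits in null sets for some $i$, so it is $P_N$-null.

Let $\varrho$ be the expected projection onto the line through $g^{-1}v_{k\Lambda_0}$. Then $Z\ge\operatorname{Tr}\varrho^2$. This vector has mean energy $O(NN_1)$ [PS, §9.4], and the vectors of energy at most $E$ span a space of dimension $e^{O(\sqrt E)}$. Hence $P_N$ has density at most $e^{C\sqrt\beta N}$. Gaussian concentration now gives the following under $P_N$.

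- The last term of (3.1) tends to $0$ in mean.
- The middle term has Gaussian-measure tails $2e^{-cN_1\min(t,t^2)}$. So it has bounded mean, and exceeds $C\beta^{-1/4}$ with probability tending to $0$.
- The Fourier coefficients of $A/N$ are tight, and every weak limit $J$ has $\mathbb E\|J\|_{L^2}^2<\infty$.

*Step 2: $J=0$.* This is the argument of Mermin and Wagner [MeW]. Let $\tau=\alpha+n\delta$, and let $\kappa_\zeta\in SU(2)_\tau$ have first column $(1+t^2)^{-1/2}(1,\zeta)$, where $t=|\zeta|\le1$. The entropy of $P_N$ relative to its translate is
$$\mathbb E[\log w(x)-\log w(\kappa_\zeta x)-\log R_{\kappa_\zeta}].$$
It does not depend on $\arg\zeta$, so we may average over the argument. Each $\Delta_\Lambda(\kappa_\zeta x)$ is $(1+t^2)^{-O(n)}$ times a polynomial in $\bar\zeta$. By subharmonicity, the first two terms contribute at most $Cnt^2$. The average of $B$ is a constant loop of size $O(nt^2)$, so the last term contributes at most $C_\beta nt^2+o(1)$.

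Thus the laws of $J$ and $\mathrm{Ad}_{\kappa_\zeta}J$ are at Hellinger distance at most $C_\beta\sqrt n\,t$. Let $\varphi$ be a smooth function of finitely many coefficients of $J$, bounded with bounded derivatives. Apply the Hellinger bound to $\langle J,Yz^{m-n}\rangle\varphi(J)$ and let $t\to0$. This gives
$$\big|\mathbb E\,\langle J,[X_\alpha,Y]z^m\rangle\varphi\big|\le C\sqrt n\,(\mathbb E|J_{n-m}|^2)^{1/2}+o(1)\qquad(n\to\infty),$$
where $o(1)$ bounds the term containing the derivative of $\varphi$. The lower limit of the right side is $0$, because $\sum\mathbb E|J_n|^2<\infty$. So $J=0$. Letting $\beta\to\infty$ slowly, we obtain $R_\kappa\to1$ in probability, on both sides.

*Step 3: the limit.* On each orbit of $SU(2)_i\times SU(2)_i$, the function $w$ is a polynomial of bounded degree, so it is at most $C$ times its mean $\bar w$. Since $R_\kappa\to1$, the conditional density of $P_N$ on the orbit is at most $(1+o(1))w/\bar w$, outside a set of probability $o(1)$. So $P_N$ is asymptotic in total variation to a law with conditional densities exactly $w/\bar w$.

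On such an orbit $\eta^{\alpha_i}=l_{11}^2$, where $l\in SL_2(\mathbb C)$ is the Levi component of $x$, and $w$ increases with $|l_{11}|$. Hence $|l_{11}|\le t$ has probability at most $t^2+o(1)$. Since $\eta^\delta=1$, the element $\eta$ is tight modulo the centre.

The conditional densities also show that $P_N$ is contiguous to its translates by $SU(2)_i\times SU(2)_i$, with tight ratios $w(\kappa_1x\kappa_2)/w(x)$. By induction on word length these ratios are tight for all $\kappa_1,\kappa_2\in\mathbf K$. So all level $k$ matrix coefficients, divided by $\sqrt w$, are tight, and therefore so are $n_\pm$. A weak limit $P$ has conditional densities $w/\bar w$ for every $i$. Let $\mu_0$ be the average of $P/w$ over rotations. ∎

### 3.2 Highest vectors

**Lemma 3.2.** *Let $\mu$ be normal, let $\Lambda,\Lambda'$ be dominant of level $k$, and assume $\Delta_{\Lambda'}\in L^2(\mu)$. Let $f\in L^2(\mu)$ have weights $(\Lambda',\Lambda)$ and be highest for the right action. Let $\nu$ be the image of $\bar f\Delta_{\Lambda'}\mu$ on $\mathbf N^+$.*

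*(a) If $\Lambda'=\Lambda$, then $\nu$ is determined by $\Lambda$ and its total mass.*

*(b) If $\Lambda'\ne\Lambda$ and $|\Lambda'+\rho|\ge|\Lambda+\rho|$, then $\nu=0$.*

*Proof.* Let $e_a$ be an orthonormal root basis of $\mathfrak n^+$, and $f_a=e_a^*$. Write $R$ and $\bar R$ for the holomorphic and antiholomorphic parts of the right action. The unitary action is then $\pi(f_a)=R(f_a)-\bar R(e_a)$.

Let $\psi$ be smooth with compact support on a finite-dimensional quotient of $\mathbf N^+$. On an orbit of a root subgroup, $f$ and $\Delta_{\Lambda'}$ are polynomials of bounded degree. The coordinates $y$ are rational of bounded degree there, so $\psi$ has uniformly bounded variation. We may therefore integrate by parts on each orbit, and obtain $\langle\pi(f_a)(\Delta_{\Lambda'}\psi),f\rangle=0$.

Apply this to $R(e_a)\psi$ and sum over $a$; the sum is finite. The Casimir identity on the dual Verma module gives
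$$2\sum R(f_a)R(e_a)=|\Lambda'+\rho|^2-|\Lambda'+\rho+\mathsf h|^2,$$
where $\mathsf h$ is the holomorphic vector field multiplying a coordinate of root $\gamma$ by $-\gamma$. By invariance under $\mathbf T$ and rotations, $\mathsf h-\bar{\mathsf h}=\Lambda-\Lambda'$ under the integral. With $\Lambda_*=(\Lambda+\Lambda')/2$ and $\mathsf h_0=(\mathsf h+\bar{\mathsf h})/2$, we get $\int(\mathcal L+V)\psi\,d\nu=0$, where
$$\mathcal L=2\sum\bar R(e_a)R(e_a)+|\mathsf h_0|^2+2(\Lambda_*+\rho,\mathsf h_0),\qquad V=|\Lambda_*+\rho|^2-|\Lambda'+\rho|^2.$$

The operator $\mathcal L$ generates the diffusion $n\mapsto a_t^{-1}na_t\,n_t$, where $(a_t,n_t)$ is a Brownian motion with drift on a finite-dimensional solvable group. Its adjoint action has all moments. So we may apply the identity to translates of $\psi$ and take expectations, which gives
$$\int e^{t\mathcal L}\psi\,d\nu=e^{-tV}\int\psi\,d\nu.$$
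In case (b), $V=\frac12(|\Lambda+\rho|^2-|\Lambda'+\rho|^2)-\frac14|\Lambda-\Lambda'|^2<0$, so $\nu=0$. In case (a), $V=0$, and $a_t^{-1}na_t\to1$ because $\Lambda+\rho$ is strictly dominant. Hence $\int\psi\,d\nu=\lim\nu(1)\,e^{t\mathcal L}\psi(1)$. ∎

### 3.3 Choice of the measure

Let $\Xi=\mathbf{AN}^-\backslash\mathcal G$. In this subsection we work modulo the centre.

**Proposition 3.3.** *There is a normal measure $\mu$ of level $k$ on a slice such that $\mu^*=\mu$, all level $k$ matrix coefficients lie in $L^2(\mu)$, and $\mu$ is carried by the graph of a section over $\Xi$.*

*Proof. Step 1: barycentres* (compare [Z]). Let $I=\emptyset$ or $\{i\}$. Let $\mathbf Q$ be the corresponding negative parabolic subgroup, with compact Levi subgroup $K_I$. There is an equivariant Borel map from probability measures on $K_I\backslash\mathbf Q$ to points of $K_I\backslash\mathbf Q$.

Indeed, on a symmetric space of nonpositive curvature a probability measure has a centre, the minimum point of the integral in $z$ of $\sqrt{1+d(\cdot,z)^2}-\sqrt{1+d(o,z)^2}$. Apply this first to the Levi quotient. Then apply it to the successive vector quotients of the unipotent radical, each time translating the centre already found to the origin.

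Choose $\Lambda\in\mathcal P_k$ vanishing on $\alpha_i^\vee$ for $i\in I$. Right translation changes $|\Delta_\Lambda|^2\mu_0$ by a function on $\mathbf Q\backslash\mathcal G$, so the conditional measures on the fibres are equivariant. Replace each by Haar measure on the $K_I$-orbit given by its barycentre. We obtain a normal, left $K_I$-invariant measure $\mu_I$, carried by a section $S_I$ over $\Xi$. By Lemma 3.2(a), all the $\mu_I$ and $\mu_0$ induce the same measure class on $\Xi$.

*Step 2: $\mathbf K$ is ergodic on $\Xi$.* Let $u$ be a bounded invariant function. We may assume it is an eigenfunction of rotations and of the left action of $\mathbf T$. If it is $\mathbf T$-invariant, Lemma 3.2 applied to $u\Delta_\Lambda$ or $\bar u\Delta_\Lambda$ shows that it is constant.

Otherwise its weight is nonzero on some $\alpha_i^\vee$, and $|u|$ is constant. View $u$ as a function for $\mu_{\{i\}}$, and multiply $\bar u$ by the left translate of $u$ under the reflection $s_i$. The product has weight a nonzero multiple of $\alpha_i$. If $u\ne0$, its $SU(2)_i$-span contains a nonconstant $\mathbf T$-invariant function, a contradiction.

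*Step 3: left invariance.* By ergodicity $S_{\{i\}}=b_iS_\emptyset$ for a constant $b_i\in\mathbf{AN}^-$, and $\mu_{\{i\}}$ is proportional to $b_i\mu_\emptyset$. The element $b_i$ commutes with $\mathbf T$ and rotations, so $b_i\in\mathbf A$. The simple roots are independent on $\mathbf A\times q^\partial$. Choose $a$ in this group with $a^{\alpha_i}=b_i^{\alpha_i}$ for all $i$. Then $\mu=a\mu_\emptyset$ is invariant under every left $SU(2)_i$. Let $S$ be its section.

*Step 4: symmetry.* Let $\mu'$ be any normal measure with $\Delta_\Lambda\in L^2(\mu')$, and write $x=bS(\xi)$. Then $b$ is invariant under the right action. By ergodicity, $b$ and $\xi$ are independent under $|\Delta_\Lambda|^2\mu'$. Taking $\mu'=\mu_0$ shows that all $\Delta_{\Lambda'}$ lie in $L^2(\mu)$. Their translates span the matrix coefficients.

Now take $\mu'=\mu^*$. The $\mathbf A$-component of $x$ has the same law under $\mu$ and $\mu^*$, so the $\mathbf A$-component of $b$ is trivial. For $\kappa\in SU(2)_i$, write $\kappa b=b'\kappa'$ with $b'\in\mathbf{AN}^-$ and $\kappa'\in K_{\{i\}}$. By left invariance $b'$ also lies in $\mathbf N^-$. In $SL_2$ this forces the $\alpha_i$-coordinate of $b$ to vanish, and then $b'=\kappa b\kappa^{-1}$. So the values of $\log b$ span a subspace of the completed $\mathfrak n^-$ stable under the raising operators of all $SU(2)_i$. Such a subspace is zero, so $b=1$. ∎

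Fix this $\mu$ and put $H=L^2(\mu)$. By symmetry, $\mu$ is also a graph over $\mathcal G/\mathbf{AN}^+$. So it is a measure on the formal completion of $\mathbf K=\mathbf G/\mathbf{AN}^+$. By Schur's lemma the matrix coefficients span a subspace
$$H_+=\bigoplus_{\Lambda\in\mathcal P_k}\bar V_\Lambda\otimes V_\Lambda .$$

**Proposition 3.4.** *Every highest vector for the right action lies in $H_+$. The same holds for the left action.*

*Proof.* Let $U$ be the space of right highest vectors of weight $\Lambda$ orthogonal to $H_+$. It is a representation of the left $\mathbf K$ and of rotations. Suppose $0\neq f\in U$ has dominant left weight $\Lambda'$. Since $f/\Delta_{\Lambda'}$ is a function of $n_+$, Lemma 3.2 gives $|\Lambda'+\rho|<|\Lambda+\rho|$.

Every weight is conjugate to a dominant one, so the left energy on $U$ is bounded below. If $U\neq0$, its lowest energy space contains a left highest vector $f$. Applying the same argument to $\overline{f(x^*)}$ gives the opposite strict inequality. So $U=0$. The last claim follows from $\mu^*=\mu$. ∎

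### 3.4 Functions of finite energy

Let $\mathcal V\subset H$ be spanned by the level $k$ matrix coefficients and the two-sided translates of the functions
$$\Delta_\Lambda\cdot(\eta^\nu/|\eta^\nu|)\cdot\psi(y),\qquad\Lambda=2\rho+(k-2h)\Lambda_0.$$
Here $\nu$ is an integral weight of level $0$, and $\psi$ is a compactly supported smooth function of finitely many coordinates. By Proposition 3.3, $\mathcal V$ is dense.

**Proposition 3.5.** *The right derivatives $\pi(Y)F$ lie in $H$ for $F\in\mathcal V$ and $Y\in\hat{\mathfrak g}$. If $0<s<\frac12$ and $k>5h/2s$, then $\sum_{n\ge1}n^{-2s}\|\pi(Xz^n)F\|^2<\infty$ for $X\in\mathfrak g_{\mathbb C}$.*

*Proof.* Let $\Pi$ be the projection of $(\bigotimes_iV_{\Lambda_i})^{\otimes2}\otimes V_{(k-2h)\Lambda_0}$ onto $V_\Lambda$. The functions $\Delta_\Lambda R(Y)y$ and $\Delta_\Lambda R(Y)\log\eta^\nu$ are matrix coefficients $\langle x\Pi J(Y)u,v_\Lambda\rangle$. Here $u$ is fixed, and $J(Y)=\sum c_jY^{(j)}$ is a combination of the actions on the tensor factors with total level $0$. This proves the first claim. Also $[X,J(Y)]=J([X,Y])$, with no central term.

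For large $n$ only $\bar R(X^*z^{-n})$ contributes to $\pi(Xz^n)F$. So it suffices to bound $t_n(u)=\sum_Y\|\Pi J(Yz^{-n})u\|^2$, where $Y$ runs over an orthonormal basis of $\mathfrak g$ and $u$ has definite energy. Sugawara's formula, applied to the vectors $\xi=\Pi J(Yz^{-n})u$, gives
$$kn\|\xi\|^2\le\sum_{j\ge1,X}\|Xz^j\xi\|^2+C\|\xi\|^2.$$
Commuting $Xz^j$ past $J$ yields
$$kn\,t_n(u)\le4h\sum_{j<n}t_j(u)+C\Big(1+t_n(u)+\sum_{u'}t_n(u')\Big),$$
with finitely many $u'$ of lower energy. By Gronwall's inequality and induction on the energy, $\sum_{j\le n}t_j(u)=O(n^{5h/k})$. Now sum by parts. ∎

## 4. Dirac operators in the homogeneous setting

From now on fix $s\in(0,\frac12)$, put $p=1-2s$, and assume $k$ is large. Constants $c,C$, and those implicit in $\lesssim$, do not depend on $k$ unless we say so.

### 4.1 The Weitzenböck formula

Fix a vertex $\sigma$ of the alcove. Its stabilizer $K=K_\sigma\subset\mathbf K$ is compact, and has all the simple roots except one, $\alpha_i$. Evaluating roots at $\sigma$ grades $\hat{\mathfrak g}$ as a twisted loop algebra, with $\mathfrak k_{\mathbb C}$ in degree $0$.

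Let $\mathfrak n$ be the part of positive degree, with a homogeneous orthonormal basis $e_a$. Write $|a|$ for the degree, $f_a=e_a^*$, and $m_a=|a|^{-2s}$. We drop $\pi$ from the notation. For $|a|=|b|$ we have $[e_a,f_b]=k|a|\delta_{ab}+X_{ab}$, with $X_{ab}\in\mathfrak k_{\mathbb C}$ bounded. Put
$$\nabla v=(\sqrt{m_a}\,e_av)_a,\qquad\mathfrak q(v)=\|\nabla v\|^2.$$

Let $W$ be the closure of $\mathcal V$ in the norm given by $\mathfrak q$, the derivatives along $\mathfrak k$, and $\|\cdot\|$. The commutation relations hold weakly on $W$. To see this, differentiate $\langle Ye^{tX}v,e^{tX}v'\rangle=\langle(\mathrm{Ad}_{e^{-tX}}Y)v,v'\rangle$ for $X$ in a root subgroup, and extend linearly. In particular the $W$-norm controls each $Y\in\hat{\mathfrak g}$, and $W$ does not depend on $\sigma$. Let $Q=\nabla^*\nabla$ be the self-adjoint operator of the form $\mathfrak q$ on each $K$-isotypic part of $W$.

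Let $\mathcal F=\wedge\mathfrak n^*$ be the Fock space, with creation and annihilation operators $\varepsilon_a,\iota_a$ and algebraic subspace $\mathcal F_{\rm fin}$. Put $\mathcal N=\sum\varepsilon_a\iota_a$ and $E=\sum|a|^p\varepsilon_a\iota_a$. The graded pieces of $\mathfrak n$ have bounded dimension, which has two consequences.

- $\mathcal N^{1+p}\lesssim E$.
- The second quantization of a band matrix with entries $O(m_a)$ is $O(\mathcal N^p)$.

On $W\otimes\mathcal F_{\rm fin}$ define
$$\mathrm d=\sum\sqrt{m_a}\,\varepsilon_ae_a,\qquad D_\sigma=\mathrm d+\mathrm d^*.$$
As quadratic forms,
$$\mathrm d\mathrm d^*+\mathrm d^*\mathrm d=Q+kE+P_0+\Theta_1\nabla+\nabla^*\Theta_1^*,\qquad \mathrm d^2=\Theta_2\nabla.\tag{4.1}$$
Here $P_0=\sum_{|a|=|b|}m_a\varepsilon_a\iota_bX_{ab}$, and $\Theta_1,\Theta_2:\mathcal F\otimes\mathfrak n^*\to\mathcal F$ are defined by
$$\Theta_1\nabla=\sum_{|a|>|b|}\sqrt{m_am_b}\,\varepsilon_a\iota_b[e_a,f_b],\qquad\Theta_2\nabla=\tfrac12\sum\sqrt{m_am_b}\,\varepsilon_a\varepsilon_b[e_a,e_b].$$
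Let $E'=E+|j|^p$ on $\mathcal F\otimes\mathfrak n^*$, where $j$ indexes the last factor.

**Lemma 4.1.** *For $\Theta=\Theta_1,\Theta_2$,*
$$\|\Theta^*\xi\|\lesssim\|E^{1/2}\xi\|,\qquad\|E'^{1/2}\Theta^*\xi\|\lesssim\|E\xi\|,\qquad\|\Theta u\|\lesssim\|E'^{1/2}u\|.$$

*Proof.* The $j$-th component of $\Theta^*$ is $m_j^{-1/2}$ times a sum of terms $\sqrt{m_am_b}\,\gamma_b\iota_a$ with structure constants as coefficients. Here $\gamma_b$ is $\varepsilon_b$ or $\iota_b$, $|b|\le|a|$, and $|j|=|a|\pm|b|$.

Restrict $|a|$ to a dyadic block $[B,2B)$, and let $E_B$ be the corresponding part of $E$. The sum is then a Fourier coefficient of the bracket of two operator-valued loops $\gamma(\theta)$ and $\iota(\theta)$. (For $\Theta_2$, the pairs lying in one block are treated separately in the same way.) The anticommutation relations give
$$\|\gamma(\theta)\|^2\lesssim\sum_{|b|<2B}m_b\lesssim B^p,\qquad\int\|\iota(\theta)\xi\|^2d\theta\lesssim m_BB^{-p}\langle E_B\xi,\xi\rangle.$$
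By Parseval's identity, the components with $|j|\in[J,2J)$ have total norm $\lesssim(J/B)^s\|E_B^{1/2}\xi\|$. They vanish for $J\ge4B$. Schur's test over dyadic $J$ and $B$ proves the first estimate.

Since $(|a|+|b|)^p$ and $|a|^p+|b|^p$ agree up to a factor $2$, the operator $\Theta^*$ maps the spectral subspace $E\in[t,2t]$ into $E'\in[t/2,4t]$. By almost orthogonality, $\|E'^{\pm1/2}\Theta^*\xi\|\lesssim\|E^{1/2\pm1/2}\xi\|$. These are the second estimate and the dual of the third. ∎

In particular
$$|\langle\Theta\nabla\varphi,\varphi\rangle|\lesssim\mathfrak q(\varphi)^{1/2}\langle E\varphi,\varphi\rangle^{1/2}.\tag{4.2}$$
Say that a $K$-finite vector has *size* at most $\ell$ if $\mathfrak k$ acts with norm at most $\ell$ on its $K$-span. Apply (4.1) in degree one to a finite family $u=(u_a)$ of such vectors in $W$. This gives
$$\|\nabla^*u\|^2\lesssim\sum\mathfrak q(u_a)+k\sum|a|^p\|u_a\|^2+(\ell+1)\|u\|^2.\tag{4.3}$$

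### 4.2 Regularity and the spectral gap

**Lemma 4.2.** *Let $v\in\operatorname{Dom}Q$ have size at most $\ell$. Then $Yv\in W$ for all $Y\in\hat{\mathfrak g}$, and $u=\nabla v$ satisfies*
$$\sum\mathfrak q(u_b)+k\sum|b|^p\|u_b\|^2\lesssim\|Qv\|^2+(\ell+1)\mathfrak q(v).$$

*Proof.* Let $U_t=e^{tX}$ lie in a root subgroup. The operator $\mathrm{Ad}\,U_t$ shifts degrees by a bounded amount and has smooth bounded entries. So the pull-back of the $W$-inner product by $U_t$ is a smooth family of bounded forms on $W$. Since $v\in\operatorname{Dom}Q$, it follows that $|\langle t^{-1}(U_t-1)v,v'\rangle_W|\le C_{v,X}\|v'\|_W$. Hence $Xv\in W$. Passing to the limit, we get
$$\mathfrak q(e_bv,v')=\langle Qv,f_bv'\rangle-\langle[e_b,Q]v,v'\rangle\qquad(v'\in W).$$
By invariance of the inner product on $\hat{\mathfrak g}$, the commutator is the form
$$[e_b,Q]=\sum_a(m_a-m_{a+b})f_a[e_b,e_a]+\sum_{|a|\le|b|}m_a[e_b,f_a]e_a,\tag{4.4}$$
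where $m_{a+b}=(|a|+|b|)^{-2s}$.

Put $\vartheta_b=\min(1,R/|b|)$ and
$$\mathsf G_N=\sum_{|b|\le N}\vartheta_b\,\mathfrak q(u_b),\qquad\mathsf F_N=\sum_{|b|\le N}\vartheta_b|b|^p\|u_b\|^2.$$
Note that $\mathsf F_\infty\lesssim R\,\mathfrak q(v)<\infty$. Take $v'=\vartheta_bm_be_bv$ and sum over $|b|\le N$. The terms of (4.4) contribute as follows.

- The terms with $|a|=|b|$ in the second sum give $k\mathsf F_N+O((\ell+1)\mathfrak q(v))$.
- The first sum gives $O(\mathsf G_N^{1/2}\mathsf F_\infty^{1/2})$. This follows from Cauchy–Schwarz, the bound $m_a-m_{a+b}\lesssim m_a\min(1,|b|/|a|)$, and
$$\sum_{|a|+|b|=j}\vartheta_bm_bm_a\min(1,|b|/|a|)^2\lesssim\vartheta_jm_j^2j.$$
- The terms with $|a|<|b|$ contain second derivatives $e_ce_av$ with $|c|=|b|-|a|$. They give $O(\mathsf G_N^{1/2}\mathsf F_N^{1/2})$, because $\vartheta_a\ge\vartheta_b$ and $\sum_{|a|<|b|}m_a/m_c\lesssim|b|$.

The term containing $Qv$ is estimated by (4.3). Altogether,
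$$\mathsf G_N+k\mathsf F_N\lesssim\mathsf F_\infty+\|Qv\|^2+(\ell+1)\mathfrak q(v).$$
Let $N\to\infty$, absorb $\mathsf F_\infty$ using that $k$ is large, and let $R\to\infty$. ∎

**Proposition 4.3.** *The operator $D_\sigma$ is essentially self-adjoint.*

*Proof.* Work in one $K$-isotypic component of $H\otimes\mathcal F$. There the $H$-components have size $\lesssim\mathcal N+C_1$, where $C_1$ depends on $k$ and the type. Put $A=Q+kE+C_2$. The part $\mathcal C$ of $\operatorname{Dom}Q\otimes\mathcal F_{\rm fin}$ in this component is a core for $A$.

By Lemma 4.2, $D_\sigma$ maps $\mathcal C$ into the form domain of $A$. By (4.1) and (4.2), this lies in the domain of the closure of $D_\sigma$. So (4.1) holds on $\mathcal C$ as an identity of operators. Lemmas 4.1 and 4.2 and (4.3) give
$$\|\Theta\nabla\varphi\|^2\lesssim\langle QE\varphi,\varphi\rangle+k^{-1}\big(\|Q\varphi\|^2+\langle(\mathcal N+C_1)Q\varphi,\varphi\rangle\big),$$
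$$\|\nabla^*\Theta^*\varphi\|^2\lesssim\langle QE\varphi,\varphi\rangle+k\|E\varphi\|^2+\langle(\mathcal N+C_1)E\varphi,\varphi\rangle,$$
$$\|P_0\varphi\|^2\lesssim\|\mathcal N^p(\mathcal N+C_1)\varphi\|^2.$$
For large $C_2$, all three are $\lesssim k^{-1}\|A\varphi\|^2$. By the Kato–Rellich theorem, $D_\sigma^2$ is essentially self-adjoint on $\mathcal C$. Hence $D_\sigma\pm i$ have dense range. ∎

Let $\Pi_\sigma$ be the projection of $H$ onto the vectors of $H_+$ killed by $\mathfrak n$.

**Proposition 4.4.** *Fix $c_0>0$. If $v\in W$ has $K$-type $\lambda$ and $\langle\lambda,\alpha_i^\vee\rangle\ge c_0k$, then*
$$\mathfrak q(v)\ge ck\,\|(1-\Pi_\sigma)v\|^2.$$

*Proof.* Let $\varphi\in W\otimes\mathcal F_{\rm fin}$ have type $\lambda$. In $P_0$, replace the action of $X_{ab}$ on $H$ by its action on $H\otimes\mathcal F$. The error is $O(\mathcal N^{1+p})=O(E)$.

The vectors $\iota_b\varphi$ have types within a bounded distance of $\lambda$. By the formula for the Casimir operator on a tensor product, the form $\sum_{|a|=|b|=n}\langle[e_a,f_b]\iota_b\varphi,\iota_a\varphi\rangle$ is at least $(\min_\alpha(\lambda,\alpha)-C)\sum\|\iota_a\varphi\|^2$. The minimum is over roots of degree $n$, and is at least $ckn$. With (4.2), this gives
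$$\|D_\sigma\varphi\|^2\ge c\big(\mathfrak q(\varphi)+k\langle E\varphi,\varphi\rangle\big).$$
So $D_\sigma^2\ge ck$ on odd vectors. By self-adjointness its nonzero spectrum on even vectors is also at least $ck$. Its kernel consists of the vectors of degree $0$ killed by $\mathfrak n$, and these lie in $H_+$ by Proposition 3.4. Finally $\|D_\sigma v\|^2=\mathfrak q(v)$. ∎

## 5. Hamiltonian $LG$-spaces and their spinors

### 5.1 Cross-sections

Let $(\mathcal M,\omega,\Phi)$ be a Hamiltonian $LG$-space with $\Phi$ proper. Let $L_k$ be a prequantum line bundle at level $k$, with curvature given by $k\omega$.

By the cross-section theorem [MW1], $\mathcal M$ is covered by open sets $LG\times_{K_\sigma}Y_\sigma$, one for each vertex. Each $Y_\sigma$ is a finite-dimensional Hamiltonian $K_\sigma$-manifold. We shrink the $Y_\sigma$ to be relatively compact in the full cross-sections, and fix an invariant partition of unity $\sum f_\sigma^2=1$.

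Along $Y_\sigma$ we have an $\omega$-orthogonal splitting $T\mathcal M=\mathfrak k^\perp\oplus TY_\sigma$. The Hermitian form $\langle\Phi(y),[e_a,f_b]\rangle$ on the degree $n$ part of $\mathfrak n$ lies between $cn$ and $Cn$. Choose an invariant compatible almost complex structure which preserves each splitting and is given by $\mathfrak n$ on $\mathfrak k^\perp$. It is constructed by descending induction on the faces of the alcove [MW2]. The spinor bundle $S=\wedge T^{*0,1}\mathcal M$ restricts to $\mathcal F\otimes S_{Y_\sigma}$.

### 5.2 Sobolev metrics

On a cross-section, the *model* metric makes the vectors $\sqrt{m_a}\,e_a$ orthonormal, and is any invariant Hermitian metric on $Y_\sigma$. The *model* connection is the sum of the canonical homogeneous connection on $\mathfrak n$ and an invariant unitary connection on $TY_\sigma$.

**Definition 5.1.** An invariant Hermitian metric and unitary connection on $T\mathcal M$ are *of Sobolev order $s$* if the following hold on each cross-section.

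1. A unitary frame is obtained from the model frame by a positive automorphism $\mathsf g(y)$ which preserves each graded piece of $\mathfrak n$ of large degree.
2. In this frame the connection differs from the model by a 1-form $\theta$. It vanishes on orbit directions of large degree, and its values shift degrees by a bounded amount.
3. The operators $\mathsf g^{\pm1}$ and $\theta$ and their derivatives are bounded.

Such data exist. On an overlap, two model metrics are diagonal in the root basis outside a finite-dimensional subspace, and are comparable. Two model connections differ by the adjoint action of $\mathfrak k_\sigma+\mathfrak k_{\sigma'}$ and terms of finite rank. So we can average the model metrics with $f_\sigma^2$, conjugate the model connections to be unitary, and average them too.

### 5.3 The Hilbert space

Let $\widehat{\mathcal M}$ be the union of the spaces $q^\partial\mathcal G\times_{K_\sigma}Y_\sigma$, modulo the centre, glued as in $\mathcal M$. Give it the product of $\mu$ with smooth invariant densities on the $Y_\sigma$ that agree on overlaps. This measure can be paired with the square of a section of $L_k$. It defines the Hilbert space
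$$\mathcal H=L^2(\widehat{\mathcal M},S\otimes L_k),$$
on which $\mathbf K$ acts unitarily from the left.

We write formulas for the complex conjugates of sections. Over a cross-section these are $K_\sigma$-equivariant sections of $H\otimes\mathcal F\otimes S_{Y_\sigma}\otimes\bar L_k$ on $Y_\sigma$. The antiholomorphic derivatives along the orbits become the operators $e_a$. A *test section* is a finite sum of compactly supported ones which have values in a finite-dimensional subspace of $\mathcal F_{\rm fin}$, are continuous into $W$, and are $C^1$ into $H$.

## 6. Dirac operators on Hamiltonian $LG$-spaces

### 6.1 Dirac operators on cross-sections

Let $\mathrm d$ be the antiholomorphic covariant derivative followed by exterior multiplication. The *Dirac operator* is
$$\mathcal D=\mathrm d+\mathrm d^*,$$
defined on test sections. It commutes with $\mathbf K$, and its symbol is Clifford multiplication.

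On a cross-section, let the index $B$ run over the basis of $\mathfrak n$ and a local model frame on $Y=Y_\sigma$. Then $\mathrm d=\sum\varepsilon'_B\nabla_B$, where $\varepsilon'_B$ is obtained from $\varepsilon_B$ by applying $\mathsf g$. The operator $\nabla_B$ is $\sqrt{m_a}\,e_a$ or an antiholomorphic derivative on $Y$, plus the second quantization of $\theta_B$. This last term is $O(\mathcal N)$, and is present for only finitely many $B$.

We include the directions of $Y$, with weight $1$, in $\mathcal N$ and $E$. Put $\mathcal E(\varphi)=\sum\|\nabla_B\varphi\|^2$.

**Proposition 6.1.** *For large $k$ and all test sections,*
$$c\big(\mathcal E(\varphi)+k\langle E\varphi,\varphi\rangle\big)-C\|\varphi\|^2\le\|\mathcal D\varphi\|^2\le C\big(\mathcal E(\varphi)+k\langle E\varphi,\varphi\rangle+\|\varphi\|^2\big).$$
*The upper bound also holds for $\mathrm d$ and $\mathrm d^*$ separately.*

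*Proof.* Commutators with cutoff functions are bounded, so we may work in one cross-section. By equivariance, with Hermitian normalizations, $X\in\mathfrak k$ acts on the factor $H$ as
$$k\langle\Phi,X\rangle+(\text{a covariant derivative along }Y)+O(1+\mathcal N).\tag{6.1}$$

Expand $\mathrm d\mathrm d^*+\mathrm d^*\mathrm d$ and $\mathrm d^2$ as in (4.1). The curvature of $L_k$ has type $(1,1)$, so it does not appear in $\mathrm d^2$. The main terms are
$$\sum\nabla_B^*\{\varepsilon_B'^*,\varepsilon'_C\}\nabla_C+k\sum\omega_{BC}\,\varepsilon'_B\varepsilon_C'^*,$$
where $\omega_{ab}=m_a\langle\Phi,[e_a,f_b]\rangle$ in the orbit directions. By §5.1 and Definition 5.1, these are comparable to $\mathcal E$ and $kE$. The remaining terms do not contain $k$, and are of four kinds.

1. The terms $\Theta_1\nabla$, $\Theta_2\nabla$ and their adjoints. Lemma 4.1 remains valid with $\varepsilon'$, since $\mathsf g$ is bounded and block diagonal.
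2. The terms from (6.1), and from rewriting finitely many $e_a$ in terms of $\nabla_a$. Each is an operator $O(\mathcal N^p)$ times either a derivative along $Y$ or an operator $O(1+\mathcal N)$.
3. Brackets of vector fields on $Y$, and the curvature of the spinor connection in the directions where it differs from the homogeneous one. These are finitely many terms, each a bounded operator times a derivative along $Y$ or an operator $O(1+\mathcal N)$.
4. The terms from $[\nabla_B,\varepsilon'_C]$, which vanishes except for finitely many $B$. Each is a bounded operator times $\sum_C\varepsilon(u_C)\nabla_C$, for a bounded band matrix $u$, or the adjoint of such a term.

A holomorphic derivative along $Y$ can be moved to the other side of the inner product, where it is antiholomorphic. Since $\mathcal N^{1+p}\lesssim E$, all four kinds are bounded as forms by
$$C\,\mathcal E(\varphi)^{1/2}\langle(1+E)\varphi,\varphi\rangle^{1/2}+C\langle(1+E)\varphi,\varphi\rangle.$$
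For large $k$ this is absorbed by the main terms, up to $C\|\varphi\|^2$. ∎

### 6.2 Self-adjointness and main theorem

**Proposition 6.2.** *For large $k$, the operator $\mathcal D$ is essentially self-adjoint.*

*Proof.* It suffices to show that a section $\varphi\in\operatorname{Dom}\mathcal D^*$ with compact support in $Y=Y_\sigma$ lies in the domain of the closure. Let $\chi$ be an invariant cutoff equal to $1$ near its support. Make $Y$ complete by a conformal change away from $\operatorname{supp}\chi$. By Proposition 4.3, the graded sum $D_\sigma\otimes1+1\otimes D_Y$ is essentially self-adjoint on test sections, where $D_Y$ is the model Dirac operator of $Y$.

Let $D_r$, $0\le r\le1$, be the operator with data $1+r\chi(\mathsf g-1)$ and $\theta=0$. Proposition 6.1 applies to it near $\operatorname{supp}\chi$, uniformly in $r$. So $D_r-D_{r'}$ is $D_r$-bounded with relative bound $O(|r-r'|)$. Finitely many applications of the Kato–Rellich theorem show that $D_1=\mathrm d_1+\mathrm d_1^*$ is essentially self-adjoint.

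Near $\operatorname{supp}\varphi$, the difference $\mathcal D-D_1$ is $O(1+\mathcal N)$. Hence, for $t>0$, the section $\varphi_t=e^{-t\mathcal N}\varphi$ satisfies $(e^{-t}\mathrm d_1+e^t\mathrm d_1^*)\varphi_t\in L^2$ weakly. For small $t$, this operator and its formal adjoint agree near $\operatorname{supp}\varphi$ with small relatively bounded perturbations of $D_1$. So $\varphi_t\in\operatorname{Dom}\bar D_1$. Since $\mathcal Ne^{-t\mathcal N}$ is bounded, also $\varphi_t\in\operatorname{Dom}\bar{\mathcal D}$.

Finally, $(e^{-t}\mathrm d+e^t\mathrm d^*)\varphi_t=e^{-t\mathcal N}\mathcal D^*\varphi$. By Proposition 6.1, $\varphi_t$ stays bounded in the graph norm of $\bar{\mathcal D}$ as $t\to0$. So $\varphi\in\operatorname{Dom}\bar{\mathcal D}$. ∎

For $\Lambda\in\mathcal P_k$, Song [S, §6] constructs an essentially self-adjoint operator $\mathcal D^S_\Lambda$ with a finite index. It acts on sections as in §5.3, with $H$ replaced by $V_\Lambda$. His quantization of $M=\mathcal M/\Omega G$ is $Q(M)=\sum\operatorname{Ind}(\mathcal D_\Lambda^S)\,V_\Lambda$.

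**Theorem 6.3.** *Let $\mathcal M$ be a Hamiltonian $LG$-space with proper moment map, with a metric and connection of Sobolev order $s\in(0,\frac12)$. There are $k_0,c>0$ such that, for every prequantization at a level $k\ge k_0$, the self-adjoint operator $\mathcal D$ on $L^2(\widehat{\mathcal M},S\otimes L_k)$ has the following properties.*

*(a) The spectrum of $\mathcal D^2$ is contained in $\{0\}\cup[ck,\infty)$.*

*(b) There are no odd harmonic spinors.*

*(c) The kernel of $\mathcal D$ is a finite sum of irreducible positive energy representations:*
$$\ker\mathcal D\cong\bigoplus_{\Lambda\in\mathcal P_k}V_\Lambda^{\oplus\operatorname{Ind}(\mathcal D^S_\Lambda)}.$$
*In particular, $\operatorname{Ind}\mathcal D=Q(M)$ in $R_k(LG)$.*

**Example 6.4.** Let $\mathcal M$ be a coadjoint orbit, prequantized at a large level $k$ by the weight $\Lambda$. Then $Q(M)=V_\Lambda$ [S, §6.2]. So the $L^2$ harmonic spinors on the infinite-dimensional flag manifold form exactly $V_\Lambda$, and there is a spectral gap above them. This is an $L^2$ Borel–Weil and vanishing theorem for loop groups.

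### 6.3 Proof of Theorem 6.3

We first show that sections of small energy are nearly annihilated by $\mathfrak n$. Let $\Phi^+$ be the $K$-dominant conjugate of $\Phi$. On $\operatorname{supp}f_\sigma$, the function $\langle\Phi^+,\alpha_i^\vee\rangle$ is bounded below by some $2c_0>0$. Call a $K$-type *good* if $\langle\lambda,\alpha_i^\vee\rangle\ge c_0k$, and *bad* otherwise.

**Lemma 6.5.** *If $\varphi$ has degree $0$ and is supported in $\operatorname{supp}f_\sigma$, then*
$$\|(1-\Pi_\sigma)\varphi\|^2\lesssim k^{-1}\big(\mathcal E(\varphi)+\|\varphi\|^2\big).$$

*Proof.* The decomposition of $H$ into $K$-types commutes with $\Pi_\sigma$, with $Q$, and with derivatives along $Y$. For good types, use Proposition 4.4.

On a type $\lambda$, let $X$ run over an orthonormal basis of $\mathfrak k$. The Casimir operator is at least $|\lambda|^2$, and the largest eigenvalue of $\Phi$ is $(\lambda,\Phi^+)$. Hence
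$$\sum_X\big(X-k\langle\Phi,X\rangle\big)^2\ge|\lambda-k\Phi^+|^2,$$
and the right side is at least $ck^2$ for bad types. By (6.1), the left side is controlled by the full gradient along $Y$. The Bochner–Kodaira formula bounds the square of this gradient by $C(\mathcal E_Y(\varphi)+k\|\varphi\|^2)$, where $\mathcal E_Y$ is the part of $\mathcal E$ along $Y$. So for bad types
$$k^2\|\varphi\|^2\lesssim\mathcal E_Y(\varphi).\tag{6.2}$$
This proves the lemma. ∎

*Proof of (a) and (b).* On odd sections $E\ge c$, so Proposition 6.1 gives $\mathcal D^2\ge ck$ there. Since $\mathcal D$ is odd and self-adjoint, the nonzero spectra of $\mathcal D^2$ on even and odd sections agree.

*Proof of (c).* Let $\varphi_0$ denote the part of $\varphi$ of degree $0$. For $\varphi\in\ker\mathcal D$, Proposition 6.1 gives
$$\mathcal E(\varphi_0)\le C\|\varphi\|^2,\qquad\|\varphi-\varphi_0\|^2\le Ck^{-1}\|\varphi\|^2.\tag{6.3}$$

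By Proposition 3.4, the summands $\bar V_\Lambda\otimes V_\Lambda$ of $H_+$ are isotypic components for the left action. Their projections therefore commute with $\mathcal D$. If $\varphi\in\ker\mathcal D$ has values in $H_+^\perp$, then $\Pi_\sigma f_\sigma\varphi_0=0$ for all $\sigma$. Lemma 6.5 and (6.3) then give $\|\varphi\|^2\lesssim k^{-1}\|\varphi\|^2$, so $\varphi=0$. Undoing the complex conjugation, we obtain
$$\ker\mathcal D=\bigoplus_\Lambda V_\Lambda\otimes\ker\mathcal D_\Lambda,$$
where $\mathcal D_\Lambda$ is the operator with $H$ replaced by $V_\Lambda$.

Let $n(t)$ be the largest dimension of a space of $V_\Lambda$-valued sections of degree $0$ on which $\mathcal E\le t\|\cdot\|^2$. By (6.3), $\dim\ker\mathcal D_\Lambda\le n(t)$ for $t\ge C$. For $t\le ck$, part (a) and the upper bound in Proposition 6.1 show that such a space projects injectively to the kernel. So
$$\dim\ker\mathcal D_\Lambda=n(t)\qquad(C\le t\le ck).\tag{6.4}$$

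We do the same for Song's operator, built with our almost complex structure. On a cross-section it is the graded sum $D_{\rm alg}\otimes1+1\otimes D_Y$, up to a bounded endomorphism [S, §6.1]. This endomorphism comes from the difference between the cubic and geometric Dirac operators of finite-dimensional flag manifolds, so its bound is independent of $k$ and $\Lambda$.

On the $K$-component of $V_\Lambda\otimes\mathcal F$ with highest weight $\nu$, Kostant's formula [S, §3.3] reads
$$D_{\rm alg}^2=|\Lambda+\rho|^2-|\nu+\rho|^2=(\Lambda-\nu,\Lambda+\nu+2\rho).$$
In degree $0$ this equals $2\sum f_ae_a$. In positive degree $\Lambda-\nu$ involves $\alpha_i$, so $D_{\rm alg}^2\ge ck$ for good $\nu$. For bad $\nu$, the argument for (6.2) gives $D_Y^2\ge ck$. The Lichnerowicz formula on $Y$ gives $D_Y^2\ge ck$ in positive $Y$-degree.

Let $\mathcal E^S$ be the form $\mathcal E$ on sections of degree $0$, with every $m_a$ replaced by $1$. We conclude that
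$$\|\mathcal D_\Lambda^S\varphi\|^2\ge c\,\mathcal E^S(\varphi_0)+ck\|\varphi-\varphi_0\|^2-C\|\varphi\|^2,\qquad\|\mathcal D_\Lambda^S\varphi_0\|^2\lesssim\mathcal E^S(\varphi_0)+\|\varphi_0\|^2.$$
As before, the odd kernel vanishes and there is a gap. If $n^S$ is the counting function of $\mathcal E^S$, then
$$\operatorname{Ind}\mathcal D_\Lambda^S=n^S(t)\qquad(C\le t\le ck).\tag{6.5}$$

It remains to compare the counting functions. Since $\mathcal E\lesssim\mathcal E^S+\|\cdot\|^2$, we have $n^S(t)\le n(C(t+1))$. Conversely, suppose $\mathcal E(\varphi)\le t\|\varphi\|^2$, and put
$$\psi=\sum_\sigma f_\sigma\Pi_\sigma f_\sigma\varphi.$$
By Lemma 6.5, $\|\psi-\varphi\|^2\lesssim k^{-1}(t+1)\|\varphi\|^2$. The $\sigma$-th term of $\psi$ is killed by $\mathfrak n$, and $\Pi_\sigma$ commutes with derivatives along $Y_\sigma$. So $\mathcal E^S(\psi)\lesssim(t+1)\|\varphi\|^2$. Hence $n(t)\le n^S(C(t+1))$ for fixed $t$ and large $k$.

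With (6.4) and (6.5), this gives $\dim\ker\mathcal D_\Lambda=\operatorname{Ind}\mathcal D^S_\Lambda$. All constants are uniform in $\Lambda\in\mathcal P_k$, so the theorem follows. ∎

## References

[AMM] A. Alekseev, A. Malkin, E. Meinrenken, *Lie group valued moment maps*, J. Differential Geom. 48 (1998).

[B] G. Baverez, *Unitarising measures for Kac–Moody algebras*, arXiv:2602.06094.

[BU] D. Borthwick, A. Uribe, *Almost complex structures and geometric quantization*, Math. Res. Lett. 3 (1996).

[F] D. Freed, *The geometry of loop groups*, J. Differential Geom. 28 (1988).

[LMS] Y. Loizides, E. Meinrenken, Y. Song, *Spinor modules for Hamiltonian loop group spaces*, J. Symplectic Geom. 18 (2020).

[LS] Y. Loizides, Y. Song, *Quantization of Hamiltonian loop group spaces*, Math. Ann. 374 (2019).

[MM] X. Ma, G. Marinescu, *The spin$^c$ Dirac operator on high tensor powers of a line bundle*, Math. Z. 240 (2002).

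[Me] E. Meinrenken, *Twisted K-homology and group-valued moment maps*, Int. Math. Res. Not. (2012).

[MW1] E. Meinrenken, C. Woodward, *Hamiltonian loop group actions and Verlinde factorization*, J. Differential Geom. 50 (1998).

[MW2] E. Meinrenken, C. Woodward, *Canonical bundles for Hamiltonian loop group manifolds*, Pacific J. Math. 198 (2001).

[MeW] N. D. Mermin, H. Wagner, *Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models*, Phys. Rev. Lett. 17 (1966).

[P1] D. Pickrell, *Invariant measures for unitary forms of Kac–Moody groups, Parts I–III*, arXiv:funct-an/9510005; see also Mem. Amer. Math. Soc. 146 (2000).

[P2] D. Pickrell, *Notes on invariant measures for loop groups*, arXiv:2207.09913.

[PS] A. Pressley, G. Segal, *Loop Groups*, Oxford University Press, 1986.

[S] Y. Song, *Dirac operators on quasi-Hamiltonian $G$-spaces*, arXiv preprint, March 2015.

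[Ta] D. Takata, *An analytic $LT$-equivariant index and noncommutative geometry*, arXiv:1701.06055.

[Te] C. Teleman, *Lie algebra cohomology and the fusion rules*, Comm. Math. Phys. 173 (1995).

[Z] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
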